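\documentclass[a4paper,12pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cHZ}{c_{\rm HZ}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{claim}{Claim}
\newtheorem{conjecture}{Conjecture}

\begin{document}

\title{Centrally symmetric counterexamples to the strong Viterbo conjecture}
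\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We disprove the strong Viterbo conjecture for centrally symmetric convex bodies.
In every sufficiently large dimension there are such bodies, arbitrarily close to the ball, whose Gromov width is smaller than their Hofer--Zehnder capacity.
They satisfy Viterbo's volume inequality.
What prevents a ball from being embedded in them is a torsion class in the equivariant cohomology of a family of loops.
\end{abstract}

\section{Introduction and main results}

By a {\it convex body} we mean a compact convex set with interior points, and we call it {\it centrally symmetric} when it is preserved by $z\mapsto -z$.
We equip $\R^{2n}=\R^n_x\times\R^n_y$ with the symplectic form $\omega_0=dx\wedge dy$.
A {\it symplectic capacity} is an invariant $c$ of $2n$-dimensional symplectic manifolds which is monotone under symplectic embeddings, is homogeneous of degree one in the symplectic form, and takes the value $\pi$ both on the unit ball $B^{2n}$ and on the cylinder $B^2\times\R^{2n-2}$.
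The capacity of a convex body $\Sigma$ is understood to be that of its interior.
The smallest capacity is the {\it Gromov width}
\begin{equation*}
c_G(\Sigma):=\sup\{\pi r^2;\ \text{the ball of radius $r$ embeds symplectically into }\Sigma\}.
\end{equation*}
Another one is the {\it Hofer--Zehnder capacity} $\cHZ$.
For a smooth convex body it equals the least action of a closed characteristic on the boundary \cite{HZ}.

Viterbo \cite{V} conjectured that $c(\Sigma)^n\le n!\vol(\Sigma)$ for all capacities $c$ and all convex bodies $\Sigma\subset\R^{2n}$.
This is obvious for $c_G$, so it would follow from the {\it strong Viterbo conjecture}, according to which all capacities agree on convex bodies.
Haim-Kislev and Ostrover \cite{HO} disproved both statements by means of a product of two pentagons.
Their example has no center of symmetry, and it left the following two conjectures open (see \cite[Question 1]{HO}, \cite{CT} and \cite[Conjecture 3.1]{TZ}).

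\begin{conjecture}[symmetric Viterbo conjecture]
\label{conj:weak}
Every centrally symmetric convex body $\Sigma\subset\R^{2n}$ satisfies $c(\Sigma)^n\le n!\vol(\Sigma)$ for every symplectic capacity $c$.
\end{conjecture}

\begin{conjecture}[strong symmetric Viterbo conjecture]
\label{conj:strong}
All symplectic capacities agree on every centrally symmetric convex body $\Sigma\subset\R^{2n}$.
\end{conjecture}

The symmetric case is the one that matters for Mahler's conjecture.
Let $K\subset\R^n$ be a centrally symmetric convex body and $K^\circ$ its polar.
Artstein-Avidan, Karasev and Ostrover \cite{AKO} proved that $\cHZ(K\times K^\circ)=4$, so that Conjecture \ref{conj:weak} contains Mahler's inequality $|K|\,|K^\circ|\ge 4^n/n!$.
In the other direction, Iriyeh and Shibata \cite[Proposition 1.5]{IS} showed that Mahler's inequality for $K$ gives Conjecture \ref{conj:weak} for all symmetric Lagrangian products $K\times T$, and they closed their paper by pointing to the strong conjecture as a further approach.
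That approach has recently succeeded for products.
The preprint \cite{O} proves $c_G(K\times K^\circ)=4$, and with it Mahler's inequality in all dimensions.
Tang and Zhang \cite{TZ} deduced Conjecture \ref{conj:strong} for all symmetric Lagrangian products.
All capacities are also known to agree on convex bodies invariant under multiplication by unit complex numbers \cite{GHR}, and on smooth domains $C^2$-close to a ball \cite{ABE}.

Our main result is that Conjecture \ref{conj:strong} is nevertheless false.

\begin{theorem}
\label{thm:main}
There is an integer $n_0$ such that, for every $n\ge n_0$, every Hausdorff neighborhood of the closed unit ball of $\R^{2n}$ contains a convex body $\Sigma$ with the following properties.
\begin{enumerate}[\upshape (i)]
\item $\Sigma$ is invariant under the four maps $(x,y)\mapsto(\pm x,\pm y)$. In particular, it is centrally symmetric.
\item $c_G(\Sigma)<\cHZ(\Sigma)$.
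\item $c(\Sigma)^n<n!\vol(\Sigma)$ for every symplectic capacity $c$.
\end{enumerate}
\end{theorem}

\begin{remark}
(i) The symmetries in Theorem \ref{thm:main} (i) are those shared by all symmetric Lagrangian products. Thus the results of \cite{O} and \cite{TZ} do not follow from these symmetries alone.
(ii) In \cite{HO} the ball of capacity $\cHZ$ fails to embed because its volume is too large. By Theorem \ref{thm:main} (iii), the obstruction here is of a different kind.
(iii) We do not settle Conjecture \ref{conj:weak}. Nor do we settle Conjecture \ref{conj:strong} in low dimensions, and we have not estimated $n_0$.
\end{remark}

The phenomenon does not depend on the regularity of the boundary.

\begin{corollary}
\label{cor:main}
The body in Theorem \ref{thm:main} can be chosen to be a polytope, or to have a $C^\infty$ boundary of positive curvature.
Its interior is not symplectomorphic to the interior of a symmetric Lagrangian product, nor to that of a convex body invariant under multiplication by unit complex numbers.
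\end{corollary}

Let us describe the idea.
By Clarke's duality, $\cHZ(\Sigma)/\pi$ is the minimum, over all loops of positive action, of the ratio of a certain energy to the action.
For the unit ball, the Fourier mode $e^{ikt}$ has ratio $k$.
We show that if $c_G(\Sigma)\ge\pi$, then the set of loops with ratio less than $3$ cannot be cohomologically larger than the unit sphere of the modes $k=1,2$, even with coefficients in $\F_p$.
Next we find a model in which no loop has ratio less than $1$, while some loop without these two modes has ratio less than $3$.
One such loop does not change the cohomological index.
However, we can attach a small copy of the model to each Hopf circle of a lower dimensional ball, with a twist.
The exceptional loops then form, up to time shift, a lens space, and its torsion raises the index.

The minimax argument follows the scheme of Ekeland and Hofer \cite{EH}, with the rational index of Fadell and Rabinowitz \cite{FR} replaced by its mod $p$ version.
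Equivariant invariants over finite fields have been used before in embedding problems, for example by Chiu \cite{Ch} and Zhang \cite{Z}.
The new ingredients are the model and the twisted construction.

The plan of the paper is the following.
Section 2 provides a lower bound for $\cHZ$ and an upper bound for $c_G$ in terms of loops.
In Section 3 we construct the model.
Theorem \ref{thm:main} is proved in Section 4, and Corollary \ref{cor:main} in Section 5.

\section{Preliminaries}

\subsection{Notations}

We identify $\R^{2n}$ with $\C^n$ by $z=x+iy$.
Then $\omega_0(z,z')=\operatorname{Im}\langle z,z'\rangle$, where $\langle z,z'\rangle=\sum_j\bar z_jz_j'$.
We put $\T:=\R/2\pi\Z$.
The $L^2$-norm of a function on $[0,\pi]$ or on $\T$ is denoted by $\|\cdot\|$.
The {\it action} of a loop $w(t)=\sum_k c_ke^{ikt}$ in $\C^n$ is
\begin{equation*}
A(w):=\frac12\int_\T\omega_0(w,\dot w)\,dt=\pi\sum_k k|c_k|^2 .
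\end{equation*}
The group $\T$ acts on loops by $(\theta\cdot w)(t)=w(t+\theta)$.
We put
\begin{equation*}
E_k:=\{ce^{ikt};\ c\in\C^n\},\quad
E^\nu:=\bigoplus_{|k|\le\nu}E_k,\quad
E^\nu_-:=\bigoplus_{-\nu\le k\le0}E_k,\quad
U:=E_1\oplus E_2 .
\end{equation*}

For an odd prime $p$, we denote by $H^*_\T$ the Borel equivariant cohomology with coefficients in $\F_p$.
We use only its standard properties (see \cite[Chapter III]{tD}).
The cohomology of a point is $\F_p[u]$ with $\deg u=2$, and the one-dimensional representation $\C_k$ of weight $k$ has Euler class $ku$.
In particular, $e(U)=2^nu^{2n}$.
If $V$ is a sum of $d$ such representations with weights prime to $p$, then the Gysin sequence of its unit sphere $S(V)$ gives
\begin{equation}
\label{eq:gysin}
H^*_\T(S(V))=\F_p[u]/(u^d).
\end{equation}

For a square integrable function $v$ from $[0,\pi]$ to a Hermitian space, we define
\begin{equation*}
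Q(v):=\frac14\int_0^\pi\!\!\int_0^\pi\sgn(t-t')\,\omega_0(v(t'),v(t))\,dt'\,dt .
\end{equation*}
Extend $v$ by $v(t+\pi)=-v(t)$ and write $v=\sum_{k\ \rm odd}v_k$, where $v_k(t)=c_ke^{ikt}$.
Then
\begin{equation}
\label{eq:Q}
Q(v)=\frac14\int_0^\pi\!\!\int_0^\pi\omega_0(v(t),v(t+h))\,dt\,dh=\frac12\sum_{k\ \rm odd}\frac{\|v_k\|^2}{k},
\end{equation}
the norms being taken on $[0,\pi]$.
This gives Wirtinger's inequality in the form
\begin{equation}
\label{eq:wirt}
\frac12\|v\|^2-Q(v)\ge\frac13\|v-v_1\|^2 .
\end{equation}

\subsection{Clarke's duality}

We call a continuous function $L:\C^n\to\R$ a {\it Lagrangian function} if it is positive outside the origin and $L(\rho v)=\rho^2L(v)$ for all $\rho\in\R$.
It need not be convex.
We put
\begin{equation}
\label{eq:H}
H_L(z):=\max_{v\in\C^n}\{\omega_0(z,v)-L(v)\},\qquad \Sigma_L:=\{z\in\C^n;\ H_L(z)\le 1/2\}.
\end{equation}
Then $\Sigma_L$ is a centrally symmetric convex body, and $2H_L$ is the square of its gauge function.
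The function $L(v)=|v|^2/2$ gives the unit ball.
The convex envelope of $L$ is $\check L(v)=\max_z\{\omega_0(z,v)-H_L(z)\}$, and Clarke's dual principle reads
\begin{equation}
\label{eq:clarke}
\cHZ(\Sigma_L)=\pi\inf\left\{\frac1{A(w)}\int_\T\check L(\dot w)\,dt;\ w\in W^{1,2}(\T,\C^n),\ A(w)>0\right\}.
\end{equation}
For smooth strictly convex bodies see \cite{Cl} and \cite[Sections 1.5 and 3.5]{HZ}.
The general case follows by approximation, since both sides are monotone and homogeneous in the body.
The next lemma rests on the familiar device of cutting a loop into two halves (cf.\ \cite{AK}).

\begin{lemma}
\label{lem:HZ}
If $\int_0^\pi L(v)\,dt\ge Q(v)$ for all $v\in L^2([0,\pi],\C^n)$, then $\cHZ(\Sigma_L)\ge\pi$.
\end{lemma}

\begin{proof}
We first check that $\check L$ satisfies the same inequality.
By continuity, we may assume that $v$ is a step function.
Write each value of $v$ as a convex combination $\sum_j\lambda_j\xi_j$ such that $\sum_j\lambda_jL(\xi_j)$ is as close as we wish to the corresponding value of $\check L$.
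Replace this value by a rapid alternation of the $\xi_j$ in the proportions $\lambda_j$.
The resulting functions converge weakly to $v$, and $Q$ is continuous along weakly convergent sequences.
Hence $\int_0^\pi\check L(v)\,dt\ge Q(v)$.

Now let $w$ be a loop, and let $v,v'$ be the restrictions of $\dot w$ to the two halves of $[0,2\pi]$.
Since $\int v'=-\int v$, we have
\begin{equation*}
A(w)=Q(v)+Q(v')+\tfrac12\,\omega_0\Bigl(\int v,\int v'\Bigr)=Q(v)+Q(v')\le\int_\T\check L(\dot w)\,dt .
\end{equation*}
The lemma follows from \eqref{eq:clarke}.
\end{proof}

\subsection{The mod $p$ estimate for the Gromov width}

\begin{proposition}
\label{prop:width}
Let $L$ be a Lagrangian function on $\C^n$ and $p$ an odd prime.
Let $Y$ be a compact metrizable $\T$-space with $u^{2n}\ne0$ in $H^*_\T(Y)$.
Assume that for some $\nu_0\ge3$ there is a continuous equivariant map $\iota:Y\to E^{\nu_0}$ such that
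\begin{equation}
\label{eq:three}
\int_\T L(\dot w)\,dt<3A(w)\quad\text{for all } w\in\iota(Y).
\end{equation}
Then $c_G(\Sigma_L)<\pi$.
\end{proposition}

\begin{proof}
By compactness, \eqref{eq:three} still holds when $3$ is replaced by some $\lambda\in(0,3)$.
Take $0<r<r_1$ with $\pi r_1^2<c_G(\Sigma_L)$.
It suffices to show that $3r^2\le\lambda$.

We use the extension after restriction principle (see \cite[Appendix A]{Sch}): on any smaller closed concentric ball, a symplectic embedding of an open ball into $\C^n$ agrees with the time one map of a compactly supported Hamiltonian isotopy.
Hence there is such an isotopy $\varphi_\tau$, $0\le\tau\le1$, with $\varphi_0=\mathrm{id}$ and $H_L(\varphi_1(z))\le1/2$ for $|z|\le r_1$.
Choose a non-integer $b>\nu_0$ and a smooth function $f\ge0$ on $[0,\infty)$ with $f=0$ on $[0,r^2]$ and $f(x)=bx/2$ for $x\ge r_1^2$.
If $b$ is large enough, then
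\begin{equation}
\label{eq:f}
f(|\varphi_1^{-1}(z)|^2)\ge\lambda\bigl(H_L(z)-1/2\bigr)\quad\text{for all } z\in\C^n .
\end{equation}
For a loop $z$ we put $\varrho(z):=\|z\|^2/2\pi$ and $\cA_\tau(z):=A(z)-G_\tau(z)$, where
\begin{equation*}
G_\tau(z):=
\begin{cases}
\displaystyle\int_\T f(|\varphi_\tau^{-1}(z(t))|^2)\,dt & \text{if } 0\le\tau\le1,\\[2ex]
\displaystyle(1+\tau)\int_\T f(|z(t)|^2)\,dt-2\pi\tau f(\varrho(z)) & \text{if } -1\le\tau\le0 .
\end{cases}
\end{equation*}
Then $G_\tau\ge0$ and $G_\tau(z)=\frac b2\|z\|^2+R_\tau(z)$, where $R_\tau$ is bounded and depends continuously on $\tau$ in the supremum norm.
Moreover, the $L^2$-gradient $\nabla R_\tau$ is a bounded continuous map of $L^2$ to itself.

The set $\mathcal V$ of critical values of $\cA_\tau$ on $W^{1,2}(\T,\C^n)$ does not depend on $\tau$.
For $\tau\ge0$ this holds because $\varphi_\tau$ preserves $A$.
For $\tau\le0$ a critical point satisfies
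\begin{equation*}
\dot z=2i\bigl((1+\tau)f'(|z|^2)-\tau f'(\varrho(z))\bigr)z .
\end{equation*}
Thus $|z|^2$ is the constant $\varrho(z)$, and the equation becomes $\dot z=2if'(|z|^2)z$.
It also follows that each nonzero element of $\mathcal V$ is a critical value of one of the functions $x\mapsto\pi kx-2\pi f(x)$, $k\in\Z$.
By Sard's theorem, $\mathcal V$ has measure zero.

Denote by $w_+$ the sum of the Fourier modes of $w$ with $k>0$.
For $w\in\iota(Y)$ we have $A(w)>0$, so $w_+\neq0$.
For $\nu\ge\nu_0$ we put
\begin{equation*}
Z^\nu:=\{\rho w_++y;\ w\in\iota(Y),\ \rho\ge0,\ y\in E^\nu_-\}.
\end{equation*}
With a constant $C$ independent of $\nu$ and $\tau$, we have
\begin{equation}
\label{eq:decay}
\cA_\tau(z)\le C-\frac{b-\nu_0}2\|z\|^2\quad\text{for } z\in Z^\nu .
\end{equation}
Let $\Gamma^\nu$ be the set of continuous equivariant maps $\psi:E^\nu\to E^\nu$ which are the identity on $E^\nu_-$ and outside a compact set.
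We define
\begin{equation*}
\sigma^\nu(\tau):=\inf_{\psi\in\Gamma^\nu}\ \sup_{z\in Z^\nu}\cA_\tau(\psi(z)),\qquad
\sigma(\tau):=\limsup_{\nu\to\infty}\sigma^\nu(\tau).
\end{equation*}
These numbers lie between $\cA_\tau(0)$ and $C$.
Since $|\sigma(\tau)-\sigma(\tau')|\le\sup|R_\tau-R_{\tau'}|$, the function $\sigma$ is continuous.

\begin{claim}
$\sigma(1)\le\pi\lambda$.
\end{claim}

Let $z=\rho w_++y\in Z^\nu$.
Taking $v=\rho\dot w/\lambda$ in \eqref{eq:H}, we get $\lambda H_L(z)\ge\rho\,\omega_0(z,\dot w)-\rho^2L(\dot w)/\lambda$.
Since $z-\rho w\in E^\nu_-$, we obtain
\begin{equation*}
A(z)-\lambda\int_\T H_L(z)\,dt\le A(z-\rho w)-\rho^2\Bigl(A(w)-\frac1\lambda\int_\T L(\dot w)\,dt\Bigr)\le0 .
\end{equation*}
By \eqref{eq:f}, $\cA_1(z)\le\pi\lambda$, and we may take $\psi=\mathrm{id}$.

\begin{claim}
$\sigma(-1)\ge3\pi r^2$.
\end{claim}

If a loop $z$ has only modes $k\ge3$ and $\varrho(z)=r^2$, then $\cA_{-1}(z)=A(z)\ge3\pi r^2$.
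We show that $\psi(Z^\nu)$ contains such a loop for every $\psi\in\Gamma^\nu$.
Let $\Pi_-$ and $\Pi_U$ be the orthogonal projections onto $E^\nu_-$ and $U$.
For large $R$ we put $D:=[0,R]\times\{y\in E_-^\nu;\ \|y\|\le R\}$ and define an equivariant map $\Phi_\psi:Y\times D\to E^\nu_-\oplus\R\oplus U$ by
\begin{equation*}
\Phi_\psi(\zeta,\rho,y):=\bigl(\Pi_-\psi(z),\ \varrho(\psi(z))-r^2,\ \Pi_U\psi(z)\bigr),\qquad z=\rho\,\iota(\zeta)_++y .
\end{equation*}
We have to show that $\Phi_\psi$ has a zero.
On $Y\times\partial D$, either $z\in E_-^\nu$ or $\|z\|$ is large.
Hence $\Phi_\psi=\Phi_{\rm id}$ there, and the first two components $(y,\varrho(z)-r^2)$ do not vanish simultaneously.
By the linear homotopy, $\Phi_\psi$ and $\Phi_{\rm id}$ pull back the Thom class of $E^\nu_-\oplus\R\oplus U$ to the same element of $H_\T^*(Y\times D,Y\times\partial D)$.

For $\Phi_{\rm id}$ this element is $\vartheta\cup e(U)$, where $\vartheta$ is the pull-back of the Thom class of $E_-^\nu\oplus\R$ by $(y,\varrho(z)-r^2)$.
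On each fiber $\{\zeta\}\times D$ the latter map has exactly one zero, which is nondegenerate.
Therefore $\vartheta$ is a Thom class of $Y\times(D,\partial D)$.
Since $e(U)=2^nu^{2n}\ne0$ in $H^*_\T(Y)$, the Thom isomorphism gives $\vartheta\cup e(U)\ne0$.
A map without zeros would pull back the Thom class to zero, so the claim follows.

\begin{claim}
If $\sigma(\tau)>0$, then $\sigma(\tau)\in\mathcal V$.
\end{claim}

Let $\Pi^\nu$ be the orthogonal projection onto $E^\nu$.
The gradient of $\cA_\tau|_{E^\nu}$ is
\begin{equation}
\label{eq:grad}
-i\dot z-bz-\Pi^\nu\nabla R_\tau(z).
\end{equation}
As $b\notin\Z$, this is an invertible linear map plus a bounded one.
Hence $\cA_\tau|_{E^\nu}$ satisfies the Palais--Smale condition.

Suppose that $a:=\sigma^\nu(\tau)$ is positive and is not a critical value of $\cA_\tau|_{E^\nu}$.
For some $\delta\in(0,a/2)$, the gradient is then bounded away from zero on $\{|\cA_\tau-a|\le2\delta\}$.
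Choose $\psi\in\Gamma^\nu$ with $\cA_\tau\le a+\delta$ on $\psi(Z^\nu)$.
By \eqref{eq:decay}, the part of $\psi(Z^\nu)$ on which $\cA_\tau\ge a-\delta$ is bounded.
We push this part into $\{\cA_\tau\le a-\delta\}$ by the negative gradient flow, cut off invariantly outside $\{|\cA_\tau-a|\le2\delta\}$ and outside a large ball.
Since $\cA_\tau\le0$ on $E^\nu_-$, the composition of $\psi$ with this flow belongs to $\Gamma^\nu$.
This contradicts the definition of $a$.

Thus, along a subsequence, there are critical points $z_\nu$ of $\cA_\tau|_{E^\nu}$ with $\cA_\tau(z_\nu)\to\sigma(\tau)$.
Since $|k-b|/(1+|k|)$ is bounded away from zero for $k\in\Z$, \eqref{eq:grad} shows that the $z_\nu$ are bounded in $W^{1,2}$.
A further subsequence converges uniformly, and weakly in $W^{1,2}$.
Its limit is a critical point of $\cA_\tau$ with value $\sigma(\tau)$, which proves the claim.

\smallskip
Since $\mathcal V$ contains no interval, $\sigma$ is locally constant wherever it is positive.
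As $\sigma$ is continuous and $\sigma(-1)>0$, it is constant on $[-1,1]$.
The first two claims now give $3r^2\le\lambda$.
\end{proof}

\section{The model}

The purpose of this section is to construct the following curve.

\begin{proposition}
\label{prop:curve}
There are a nonempty finite set $J$ of odd integers with $1\notin J$, and numbers $\alpha_m>0$ $(m\in J)$, such that the curve
$\gamma(\theta):=(\alpha_me^{im\theta})_{m\in J}$ in $\C^J$ satisfies
\begin{equation}
\label{eq:gap}
q_0:=\sup_s Q(\gamma\circ s)<\frac{3\pi}2\sum_{m\in J}\frac{\alpha_m^2}m .
\end{equation}
Here $s$ runs over all measurable maps from $[0,\pi)$ to $\T$.
\end{proposition}

We extend each $s$ to $\R$ by $s(t+\pi)=s(t)+\pi$, and denote by $\cS$ the set of maps so obtained.
Let $\cS_0\subset\cS$ consist of those $s$ for which $3s(t)-t$ is constant in $\T$.
We consider continuous functions $\phi:\T\to\R$ with
\begin{equation}
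\label{eq:sym}
\phi(-\theta)=-\phi(\theta),\qquad \phi(\pi-\theta)=\phi(\theta).
\end{equation}
Their Fourier series involve only the functions $\phi_m(\theta):=\sin m\theta$ with $m$ odd.
We put
\begin{equation*}
I(\phi,s):=\frac1\pi\int_0^\pi\!\!\int_0^\pi\phi\bigl(s(t+h)-s(t)\bigr)\,dt\,dh,\qquad
I_0(\phi):=3\int_0^\pi\phi(\theta)\,d\theta .
\end{equation*}
By \eqref{eq:Q}, for every odd integer $m$ we have
\begin{equation}
\label{eq:Im}
I(\phi_m,s)=\frac4\pi Q(e^{ims}),\qquad I_0(\phi_m)=\frac6m .
\end{equation}
We first treat the maps in $\cS_0$, by counting modulo three.

\begin{lemma}
\label{lem:count}
There are $\delta>0$ and a continuous function $\phi$ satisfying \eqref{eq:sym} and $\int_0^\pi\phi(\theta)\sin\theta\,d\theta=0$, such that $I(\phi,s)\le I_0(\phi)-\delta$ for all $s\in\cS_0$.
\end{lemma}

\begin{proof}
Let $s\in\cS_0$.
Then
\begin{equation*}
s(t+h)-s(t)=\frac h3+\frac{2\pi}3\,j(t,h)\quad\text{in }\T,
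\end{equation*}
where $j(t,h)\in\{0,1,-1\}$ is $\pi$-periodic in $t$.
Let $P_\pm(h)$ be the proportion of those $t\in[0,\pi)$ for which $j(t,h)=\pm1$, and put $P:=P_++\frac12P_-$.

Suppose that $h_1+h_2+h_3=\pi$.
The increments of $s$ over three consecutive intervals of these lengths add up to $\pi$, so the three corresponding values of $j$ add up to $1$ modulo $3$.
Hence one of them equals $1$, or two of them equal $-1$.
Averaging over the initial point, we obtain
\begin{equation}
\label{eq:tri}
P(h_1)+P(h_2)+P(h_3)\ge1 .
\end{equation}

Let $\eta>0$ be small.
Take continuous probability densities $\beta_0$ and $\tilde\beta$ with compact supports in $(\pi/3-\eta,\pi/3+\eta)$ and $(0,\eta)$, respectively, and put
$\beta(h):=\frac23\beta_0(h)+\frac16\beta_0(\frac{\pi-h}2)$.
Then $\beta$ is a probability density supported near $\pi/3$, and \eqref{eq:tri} gives
\begin{equation}
\label{eq:third}
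\int\beta(h)P(h)\,dh=\frac13\int\beta_0(h)\bigl(2P(h)+P(\pi-2h)\bigr)\,dh\ge\frac13 .
\end{equation}
We define $\phi$ on $[0,\pi/2]$ by
\begin{equation*}
\phi\Bigl(\frac h3\Bigr)=0,\quad
\phi\Bigl(\frac{\pi-h}3\Bigr)=-\beta(h),\quad
\phi\Bigl(\frac{\pi+h}3\Bigr)=\frac12\beta(h)+\mu\tilde\beta(h)
\qquad\Bigl(0\le h\le\frac\pi2\Bigr),
\end{equation*}
and extend it by \eqref{eq:sym}.
The constant $\mu$ is chosen so that $\phi$ is orthogonal to $\sin\theta$, that is,
\begin{equation*}
\begin{aligned}
\mu\int\tilde\beta(h)\sin\frac{\pi+h}3\,dh
&=\int\beta(h)\Bigl(\sin\frac{\pi-h}3-\frac12\sin\frac{\pi+h}3\Bigr)dh\\
&=\frac{\sqrt3}2\int\beta(h)\sin\Bigl(\frac\pi6-\frac h3\Bigr)dh .
\end{aligned}
\end{equation*}
As $\eta\to0$, we have $\mu\to\sin(\pi/18)$.
The function $3x-4x^3$ is increasing on $[0,1/2]$; it equals $1/2$ at $x=\sin(\pi/18)$ and is smaller than $1/2$ at $x=1/6$.
Hence $\sin(\pi/18)>1/6$, and we can fix $\eta$ so that $\mu>1/6$.

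On the one hand,
\begin{equation*}
I_0(\phi)=6\int_0^{\pi/2}\phi(\theta)\,d\theta=2\Bigl(-1+\frac12+\mu\Bigr)=2\mu-1 .
\end{equation*}
On the other hand, $s(t+\pi)-s(t+h)=\pi-(s(t+h)-s(t))$, so the inner integral in $I(\phi,s)$ is invariant under $h\mapsto\pi-h$.
For $0\le h\le\pi/2$, the values of $\phi(h/3+2\pi j/3)$ at $j=0,1,-1$ are $0$, $-\beta(h)$ and $-\frac12\beta(h)-\mu\tilde\beta(h)$, respectively.
By \eqref{eq:third}, we obtain
\begin{equation*}
I(\phi,s)=-2\int_0^{\pi/2}\bigl(\beta P+\mu\tilde\beta P_-\bigr)\,dh\le-\frac23 .
\end{equation*}
Thus the lemma holds with $\delta=2\mu-1/3>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curve}]
We replace the function $\phi$ of Lemma \ref{lem:count} by a Fej\'er mean of high order.
Then $\phi$ is a finite combination of the $\phi_m$ with odd $m\ge3$, and $I(\phi,s)\le I_0(\phi)-\delta/2$ for all $s\in\cS_0$.

Let $s\in\cS$ be arbitrary.
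Put $v:=e^{3is}$ and $d:=I_0(\phi_3)-I(\phi_3,s)$.
By \eqref{eq:wirt} and \eqref{eq:Im},
\begin{equation*}
\frac13\|v-v_1\|^2\le\frac\pi2-Q(v)=\frac\pi4\,d .
\end{equation*}
Write $v_1(t)=\rho e^{i(t+\theta_0)}$ with $\rho\ge0$.
Since $|v|=1$, we have $|v(t)-e^{i(t+\theta_0)}|\le2|v(t)-v_1(t)|$.
For $t\in[0,\pi)$, let $\tilde s(t)$ be a solution of $3\tilde s(t)=t+\theta_0$ nearest to $s(t)$, chosen measurably.
Then $\tilde s\in\cS_0$ and $\dist(s(t),\tilde s(t))\le\frac\pi3|v(t)-v_1(t)|$.
As $\phi$ is Lipschitz, there is a constant $C$ independent of $s$ with $I(\phi,s)\le I(\phi,\tilde s)+C\sqrt d$.
Therefore $\hat\phi:=\phi+(C^2/\delta)\phi_3$ satisfies
\begin{equation*}
I(\hat\phi,s)-I_0(\hat\phi)\le-\frac\delta2+C\sqrt d-\frac{C^2}\delta d\le-\frac\delta4\quad\text{for all } s\in\cS .
\end{equation*}
Using $\phi_{-m}=-\phi_m$, we write $\hat\phi=\sum_{m\in J}\alpha_m^2\phi_m$, where $\alpha_m>0$ and $J$ consists of odd integers with $|m|\ge3$.
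By \eqref{eq:Im}, we have $Q(\gamma\circ s)=\frac\pi4I(\hat\phi,s)$, and the right-hand side of \eqref{eq:gap} equals $\frac\pi4I_0(\hat\phi)$.
\end{proof}

From now on we fix $J$ and $\gamma$, and a number $\kappa$ such that
\begin{equation}
\label{eq:kappa}
q_0<\pi\kappa<\frac{3\pi}2\sum_{m\in J}\frac{\alpha_m^2}m .
\end{equation}

\begin{lemma}
\label{lem:g}
For every $\Lambda>1$ there is a bounded Lipschitz function $g:\C^J\to\R$ with the following properties.
\begin{enumerate}[\upshape (i)]
\item $g$ is invariant under complex conjugation and under $(v_m)\mapsto(e^{im\theta}v_m)$ for all $\theta\in\T$. In particular, $g$ is even.
\item $\frac\Lambda2|\gamma(\theta)|^2+g(\gamma(\theta))=\kappa$ for all $\theta\in\T$.
\item There is $\delta>0$ such that, for all $v\in L^2([0,\pi],\C^J)$,
\begin{equation*}
\int_0^\pi\Bigl(\frac\Lambda2|v|^2+g(v)\Bigr)dt-Q(v)\ge\delta\,(1+\|v\|^2).
\end{equation*}
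\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ be the constant value of $|\gamma|$, and put $C_0:=(\Lambda+\pi/2)R$.
We define
\begin{equation*}
g(v):=\kappa-\frac\Lambda2R^2+\min\Bigl\{C_0\dist(v,\gamma(\T)),\ \frac{C_0^2}{\Lambda-1}\Bigr\}.
\end{equation*}
Properties (i) and (ii) are clear.
For (iii), we write $v=\gamma\circ s+e$, where $s$ is measurable and $|e(t)|=\dist(v(t),\gamma(\T))$.
The definition of $Q$ and \eqref{eq:wirt} give
\begin{equation*}
Q(v)\le q_0+\frac{\pi R}2\int_0^\pi|e|\,dt+\frac12\|e\|^2 .
\end{equation*}
Moreover, $|v|^2\ge R^2-2R|e|+|e|^2$.
Hence the left-hand side in (iii) is at least
\begin{equation*}
\pi\kappa-q_0+\int_0^\pi\Bigl(\frac{\Lambda-1}2|e|^2-C_0|e|+\min\Bigl\{C_0|e|,\frac{C_0^2}{\Lambda-1}\Bigr\}\Bigr)dt
\ge\pi\kappa-q_0+\frac{\Lambda-1}4\|e\|^2 ,
\end{equation*}
where we used $C_0|e|\le\frac{\Lambda-1}4|e|^2+\frac{C_0^2}{\Lambda-1}$.
Since $\pi\kappa>q_0$ and $\|v\|^2\le2\pi R^2+2\|e\|^2$, (iii) follows.
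\end{proof}

\section{The twisted body}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We put $N:=2|J|+1$ and $n_0:=N(|J|+1)$, and let $n\ge n_0$.
We fix a prime $p>\max_{m\in J}|m|+2$ and a positive integer $\ell$ such that
\begin{equation}
\label{eq:ell}
3\ell\equiv1\pmod p .
\end{equation}
Write $\C^n=\C^N\times\C^{n-N}$.
In the second factor we choose pairwise disjoint blocks of $N$ coordinates, one for each $m\in J$.
For a unit vector $\xi\in\C^N$, let $e_m(\xi)$ be the unit vector in the block of $m$ obtained by normalizing
\begin{equation*}
(\xi_1^{\ell m},\dots,\xi_N^{\ell m})\ \text{ if } m>0,\qquad
(\bar\xi_1^{\,\ell|m|},\dots,\bar\xi_N^{\,\ell|m|})\ \text{ if } m<0 .
\end{equation*}
The vectors $e_m(\xi)$ are orthonormal, depend smoothly on $\xi$, and satisfy
\begin{equation}
\label{eq:twist}
e_m(e^{i\theta}\xi)=e^{i\ell m\theta}e_m(\xi),\qquad e_m(\bar\xi)=\overline{e_m(\xi)} .
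\end{equation}

Fix $\Lambda\in(1,3/2)$, and let $g$ be given by Lemma \ref{lem:g}.
For $a\in\C^N\setminus\{0\}$ and $b\in\C^{n-N}$ we put
\begin{equation*}
\pi_a(b):=\bigl(\langle e_m(a/|a|),b\rangle\bigr)_{m\in J}\in\C^J,\qquad
\Theta(a,b):=|a|^2\,g\Bigl(\frac{\pi_a(b)}{|a|}\Bigr),
\end{equation*}
and we set $\Theta(0,b):=0$.
By \eqref{eq:twist} and Lemma \ref{lem:g} (i), $\Theta$ is even, is invariant under complex conjugation, and satisfies
\begin{equation}
\label{eq:phase}
\Theta(e^{i\theta}a,b)=\Theta(a,b).
\end{equation}
It is homogeneous of degree two.
The derivative of $\pi_a(b)/|a|$ with respect to $a$ is $O(|b|/|a|^2)$, and $g$ is bounded and Lipschitz.
Hence
\begin{equation}
\label{eq:lip}
|\Theta(a,b)|\le C|a|^2,\qquad
|\Theta(a,b)-\Theta(a',b)|\le C|a-a'|\,(|a|+|a'|+|b|).
\end{equation}
In particular, $\Theta$ is continuous.
For small $\varepsilon>0$, we define a Lagrangian function and a convex body by
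\begin{equation*}
L(a,b):=\frac12|a|^2+\frac\Lambda2|b|^2+\Theta(\varepsilon a,b),\qquad \Sigma:=\Sigma_L .
\end{equation*}
Below, $C$ and $\delta$ denote positive constants which do not depend on $\varepsilon$ and may change from line to line.

Since $L$ is even and invariant under conjugation, so is $H_L$.
This proves (i).
By \eqref{eq:lip}, $\Sigma$ lies between the two ellipsoids
\begin{equation*}
\Bigl\{(z',z'')\in\C^N\times\C^{n-N};\ \frac{|z'|^2}{1\mp C\varepsilon^2}+\frac{|z''|^2}\Lambda\le1\Bigr\}.
\end{equation*}
It follows that, for every capacity $c$,
\begin{equation}
\label{eq:ell2}
c(\Sigma)\le\pi(1+C\varepsilon^2),\qquad n!\vol(\Sigma)\ge\pi^n(1-C\varepsilon^2)^N\Lambda^{n-N},
\end{equation}
which proves (iii) for small $\varepsilon$.
If we first take $\Lambda$ close to $1$ and then $\varepsilon$ small, $\Sigma$ is as close to the unit ball as we wish.
It remains to prove (ii).
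We shall show that $c_G(\Sigma)<\pi\le\cHZ(\Sigma)$ for all small $\varepsilon$.

\begin{claim}
If $\varepsilon$ is small, then $\cHZ(\Sigma)\ge\pi$.
\end{claim}

We verify the assumption of Lemma \ref{lem:HZ}.
Let $(a,b)\in L^2([0,\pi],\C^N\times\C^{n-N})$, and let $a_1(t)=ce^{it}$ be the component of $a$ appearing in \eqref{eq:wirt}.
We first show that
\begin{equation}
\label{eq:fiber}
\int_0^\pi\Bigl(\frac\Lambda2|b|^2+\Theta(\varepsilon a_1,b)\Bigr)dt-Q(b)\ge\delta\bigl(\varepsilon^2\|a_1\|^2+\|b\|^2\bigr).
\end{equation}
If $c=0$, this follows from \eqref{eq:wirt} and $\Lambda>1$.
If $c\ne0$, then \eqref{eq:phase} gives $\Theta(\varepsilon a_1,b)=\varepsilon^2|c|^2g(v)$, where $v=\pi_c(b)/(\varepsilon|c|)$.
Let $b^\perp$ be the component of $b$ orthogonal to the complex span of the fixed vectors $e_m(c/|c|)$.
Then
\begin{equation*}
\|b\|^2=\varepsilon^2|c|^2\|v\|^2+\|b^\perp\|^2,\qquad Q(b)=\varepsilon^2|c|^2Q(v)+Q(b^\perp).
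\end{equation*}
Applying Lemma \ref{lem:g} (iii) to $v$ and \eqref{eq:wirt} to $b^\perp$, we get \eqref{eq:fiber}.

Put $a':=a-a_1$.
By \eqref{eq:wirt}, \eqref{eq:lip} and \eqref{eq:fiber}, we obtain
\begin{equation*}
\begin{aligned}
\int_0^\pi L(a,b)\,dt-Q(a)-Q(b)
\ge{}&\frac13\|a'\|^2+\delta\bigl(\varepsilon^2\|a_1\|^2+\|b\|^2\bigr)\\
&-C\varepsilon\|a'\|\bigl(\varepsilon\|a_1\|+\varepsilon\|a'\|+\|b\|\bigr).
\end{aligned}
\end{equation*}
For small $\varepsilon$, the right-hand side is a positive definite quadratic form in $\|a'\|$, $\varepsilon\|a_1\|$ and $\|b\|$.
This proves the claim.

\smallskip
Next we construct the family of loops required in Proposition \ref{prop:width}.
Let $X:=S^{2N-1}\times\T$.
For $x=(\xi,s)\in X$ we define a loop by
\begin{equation*}
w_x(t):=\Bigl(\frac{e^{3it}}{3i}\,\xi,\ \ \varepsilon\sum_{m\in J}\frac{\alpha_m}{im}\,e^{im(t+s)}e_m(\xi)\Bigr).
\end{equation*}
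Since $1,2\notin J$, it is orthogonal to $U$.
By \eqref{eq:twist}, the map $x\mapsto w_x$ is equivariant when $\T$ acts on $X$ by
\begin{equation}
\label{eq:action}
\theta\cdot(\xi,s)=\bigl(e^{3i\theta}\xi,\ s+(1-3\ell)\theta\bigr).
\end{equation}
Let $F_x\subset U$ be the complex span of the $2|J|$ loops
\begin{equation}
\label{eq:F}
t\mapsto\bigl(0,\,e^{ikt}e_m(\xi)\bigr)\qquad(k=1,2,\ \ m\in J),
\end{equation}
and let $W_x$ be its orthogonal complement in $U$.
Thus $X\times U=W\oplus F$ as equivariant vector bundles over $X$.

\begin{claim}
If $\varepsilon$ is small, then $\int_\T L(\dot w)\,dt<3A(w)$ for every nonzero loop $w=\rho w_x+\eta$ such that either $\rho>0$ and $\eta\in W_x$, or $\rho=0$ and $\eta\in U$.
\end{claim}

By \eqref{eq:phase} and Lemma \ref{lem:g} (ii), we have $L(\dot w_x)=\frac12+\varepsilon^2\kappa$.
Also $A(w_x)=\frac\pi3+\pi\varepsilon^2\sum_m\alpha_m^2/m$.
Hence \eqref{eq:kappa} gives
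\begin{equation}
\label{eq:gain1}
3A(w_x)-\int_\T L(\dot w_x)\,dt=\varepsilon^2\Bigl(3\pi\sum_{m\in J}\frac{\alpha_m^2}m-2\pi\kappa\Bigr)\ge\delta\varepsilon^2 .
\end{equation}
Write $\eta=(\eta',\eta'')$ according to $\C^N\times\C^{n-N}$.
Since $3k>\Lambda k^2$ for $k=1,2$, we have
\begin{equation}
\label{eq:gain2}
3A(\eta)-\frac12\|\dot\eta'\|^2-\frac\Lambda2\|\dot\eta''\|^2\ge\delta\|\dot\eta\|^2 .
\end{equation}
The loops $w_x$ and $\eta$ have no frequency in common.
So there are no cross terms between them, either in $A$ or in the quadratic part of $L$.
To treat the remaining part of $L$, write $\rho\dot w_x=(a,b)$.
Then $\Theta(\varepsilon a,b+\dot\eta'')=\Theta(\varepsilon a,b)$: for $\rho>0$ this holds because $\pi_\xi(\dot\eta'')=0$, and for $\rho=0$ both sides vanish.
Since $|a|=\rho$ and $|b|\le C\varepsilon\rho$, it follows from \eqref{eq:lip} that
\begin{equation*}
\int_\T\bigl|\Theta(\varepsilon(a+\dot\eta'),b+\dot\eta'')-\Theta(\varepsilon a,b)\bigr|\,dt
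\le C\varepsilon\|\dot\eta\|\bigl(\varepsilon\rho+\|\dot\eta\|\bigr).
\end{equation*}
Together with \eqref{eq:gain1} and \eqref{eq:gain2}, this yields
\begin{equation*}
3A(w)-\int_\T L(\dot w)\,dt\ge\delta\bigl(\varepsilon^2\rho^2+\|\dot\eta\|^2\bigr)-C\varepsilon\|\dot\eta\|\bigl(\varepsilon\rho+\|\dot\eta\|\bigr).
\end{equation*}
For small $\varepsilon$, the right-hand side is positive definite in $\varepsilon\rho$ and $\|\dot\eta\|$, and the claim follows.

\smallskip
Let $D(W)$ and $S(W)$ be the unit disc bundle and the unit sphere bundle of $W$.
We define $Y$ by attaching $D(W)$ to the sphere $S(U)$ along the map $S(W)\ni(x,\eta)\mapsto\eta$.
It is a compact metrizable $\T$-space.
We define a continuous equivariant map $\iota$ on $Y$ by
\begin{equation*}
\iota(x,\eta):=\sqrt{1-\|\eta\|^2}\;w_x+\eta\ \text{ on } D(W),\qquad \iota(\eta):=\eta\ \text{ on } S(U).
\end{equation*}
Its values are trigonometric polynomials of bounded degree, and they satisfy \eqref{eq:three} by the preceding claim.

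\begin{claim}
$u^{2n}\neq0$ in $H^*_\T(Y)$.
\end{claim}

We first compute the Euler class of $F$.
By \eqref{eq:action}, $X=S((\C_3)^N)\times S(\C_{1-3\ell})$.
The first factor has cohomology $\F_p[u]/(u^N)$ by \eqref{eq:gysin}.
The circle bundle $X\to S((\C_3)^N)$ has Euler class $(1-3\ell)u$, which vanishes by \eqref{eq:ell}.
By the Gysin sequence, $\F_p[u]/(u^N)$ injects into $H^*_\T(X)$.

By \eqref{eq:twist}, the time shift by $\theta$ sends the loop \eqref{eq:F} at $x$ to $e^{i(k-3\ell m)\theta}$ times the corresponding loop at $\theta\cdot x$.
Hence $F\cong X\times\bigoplus_{k,m}\C_{k-3\ell m}$, and \eqref{eq:ell} gives
\begin{equation*}
e(F)=\Bigl(\prod_{m\in J}(1-m)(2-m)\Bigr)u^{2|J|}\in H^*_\T(X).
\end{equation*}
Each factor in the product is a nonzero integer of absolute value less than $p$, and $2|J|<N$.
Therefore $e(F)\ne0$.

Now consider the equivariant map $\Pi_U\circ\iota:Y\to U$, which does not vanish on $S(U)$.
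It pulls back the Thom class of $U$ to an element
\begin{equation*}
\tilde e\in H^{4n}_\T(Y,S(U))\cong H^{4n}_\T(D(W),S(W)),
\end{equation*}
whose image in $H^{4n}_\T(Y)$ is $e(U)=2^nu^{2n}$.
On $D(W)$ the map is $(x,\eta)\mapsto\eta$, that is, the inclusion of $W$ into $W\oplus F$.
Thus $\tilde e$ is the product of the Thom class of $W$ with $e(F)$, and it is nonzero by the Thom isomorphism.
Finally, $H^{4n-1}_\T(S(U))=0$ by \eqref{eq:gysin}, so the map $H^{4n}_\T(Y,S(U))\to H^{4n}_\T(Y)$ is injective.
This proves the claim.

\smallskip
Proposition \ref{prop:width} now gives $c_G(\Sigma)<\pi$, and the proof is complete.
\end{proof}

\begin{remark}
Both the twist and the finite field are used in an essential way.
With rational coefficients, $u$ vanishes on $X$, because $1-3\ell\neq0$.
For constant vectors $e_m$, which corresponds to $\ell=0$, it vanishes on $X$ with any coefficients.
\end{remark}

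\section{From the twisted body to smooth bodies and polytopes}

We recall the two results with which our examples are compared.

\begin{proposition}[{\cite[Theorem 2.3]{TZ}, \cite[Proposition 1.4]{GHR}}]
\label{prop:known}
All symplectic capacities agree on a convex body in $\R^{2n}$ in each of the following cases.
\begin{enumerate}[\upshape (i)]
\item It is the product of centrally symmetric convex bodies $K\subset\R^n_x$ and $T\subset\R^n_y$.
\item It is invariant under $z\mapsto e^{i\theta}z$ for all $\theta\in\T$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $\Sigma$ be the body constructed in Section 4, and let $G$ be the group of the four maps $(x,y)\mapsto(\pm x,\pm y)$.
For every $\eta>0$ there is a $G$-invariant convex body $\Sigma'$ with $(1-\eta)\Sigma\subset\Sigma'\subset(1+\eta)\Sigma$ which is a polytope, namely the convex hull of a sufficiently dense finite invariant subset of $\Sigma$.
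By Schneider's approximation theorem \cite{Sc}, which preserves orthogonal symmetries, there is also one with a $C^\infty$ boundary of positive curvature.
Every capacity satisfies
\begin{equation*}
(1-\eta)^2c(\Sigma)\le c(\Sigma')\le(1+\eta)^2c(\Sigma).
\end{equation*}
Hence, for small $\eta$, $\Sigma'$ inherits property (ii) of Theorem \ref{thm:main}.
It also inherits (iii), because the bounds \eqref{eq:ell2} are uniform in $c$.
The last assertion follows from (ii) and Proposition \ref{prop:known}, since $c_G$ and $\cHZ$ are symplectic invariants of the interior.
\end{proof}

The same argument shows that, for $n\ge n_0$, Conjecture \ref{conj:strong} fails on a nonempty open set of centrally symmetric convex bodies, and that the ball lies in the closure of this set.
In particular, Conjecture \ref{conj:weak} cannot be proved in general by embedding balls of capacity close to $\cHZ$, as was done for Mahler's inequality in \cite{O}.

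\end{document}
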